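\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\II}{\mathcal I}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Chaotic threshold dynamics]{Chaotic threshold dynamics for the cubic nonlinear Klein-Gordon equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing cubic Klein-Gordon equation on $\R^{1+3}$ without radial symmetry. Near the energy of the ground state $Q$, solutions on the threshold between scattering and blow-up settle down to a soliton. We show that just above four times this energy the threshold carries chaotic dynamics. We construct solutions with Schwartz data in which four ground states orbit one another for all positive times. They form two rotating pairs which meet infinitely often, and at each meeting they keep or exchange partners, as dictated by an arbitrary binary sequence with bounded runs. The main difficulty is that the forces between the solitons are not integrable in time, so these solutions cannot be built backward from infinity in the usual way. We work forward in time, and prove that the radiation forgets its past fast enough never to disrupt the motion.
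\end{abstract}

\maketitle

\section{Introduction}

We are concerned with real-valued solutions of
\begin{equation}\label{NLKG}
(\Box+1)u=u^3,\qquad u[0]=(u_0,u_1)\in\HH:=H^1(\R^3)\times L^2(\R^3),
\end{equation}
where $\Box=\partial_t^2-\Delta$ and $u[t]=(u(t),u_t(t))$. The flow conserves
\[
E(u,u_t)=\tfrac12\|u_t\|_{L^2}^2+J(u),\qquad J(u)=\int_{\R^3}\tfrac12|\nabla u|^2+\tfrac12u^2-\tfrac14u^4\,dx .
\]
Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$. The operator $L_+=-\Delta+1-3Q^2$ has a single negative eigenvalue $-k^2$, with positive normalized eigenfunction $\rho$.

Below the energy $J(Q)$, every solution scatters to zero or blows up \cite{PS,IMN}. Slightly above it, Nakanishi and Schlag \cite{NS1,NS2,NSbook} showed that these two regimes are separated by a hypersurface, on which solutions scatter to a soliton. G\'omez and Krieger \cite{GK} recently made the radial picture effective, by bounding the scattering norm in terms of the distance to this hypersurface. What happens on the threshold at larger energies is a basic open question; see \cite{DoS} for numerical experiments in the radial case.

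The soliton resolution conjecture suggests looking at multi-solitons. Those known for \eqref{NLKG} are of two kinds:
\begin{itemize}
\item solitons with distinct asymptotic velocities, constructed by C\^ote and Mu\~noz \cite{CM} and classified by Chen and Jendrej \cite{CJ};
\item pairs which recede from each other along a line, at distance asymptotic to $2\log t$, found by Aryan \cite{Ar}.
\end{itemize}
In both cases the configuration expands with a limiting shape. The same is true of the kink clusters in \cite{JL} and of the Hartree two-solitons in \cite{KMR}. Bound motions of solitons have been justified on long but finite time intervals, for instance in \cite{GS}, and chaotic soliton interactions have been analyzed in reduced models \cite{GH}. Chaotic exchanges of energy over long finite times occur on tori \cite{GGMP}. It is natural to ask whether such behavior can last forever on $\R^3$, where the solution is free to radiate. We show that it can.

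To state the result we need some notation. Let $g_i$ be the rotation by $\pi$ about the $x_i$-axis, and let $G=\{\mathrm{Id},g_1,g_2,g_3\}$. For $N\ge2$, let $\Sigma_N$ be the Cantor set of sequences $\sigma\in\{1,2\}^{\mathbb N_0}$ which do not contain $N+1$ consecutive equal terms. Given $\sigma$, define $c_j(\theta)$ on $I_n=[n\pi/2,(n+1)\pi/2]$ to be $1$ if $\sigma_n=j$ and $0$ otherwise. Then define an orthonormal frame by
\begin{equation}\label{frame}
\bn_j'=c_j\bt,\qquad \bt'=-c_1\bn_1-c_2\bn_2,\qquad (\bn_1,\bn_2,\bt)(0)=(\be_1,\be_2,\be_3),
\end{equation}
and put $\Gamma_\sigma=\bn_1+\bn_2$.

The curve $\Gamma_\sigma$ is $C^1$. It is made of quarters of the circles inscribed in the faces of the cube $[-1,1]^3$. As $\theta$ runs through $I_n$, the four points $g\Gamma_\sigma(\theta)$, $g\in G$, form two pairs which rotate in opposite senses in parallel planes. At $\theta=n\pi/2$ they form a square. They keep their partners there if $\sigma_n=\sigma_{n-1}$, and exchange them otherwise.

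\begin{theorem}\label{main}
Let $N\ge2$ and $\eta>0$. For every sufficiently large $R_0$ there is a three-parameter family of Schwartz data $u_\xi[0]$, given by \eqref{data}, with the following property. For each $\sigma\in\Sigma_N$ there is a $\xi$ such that $u=u_\xi$ exists for all $t\geq0$, has energy in $(4J(Q),4J(Q)+\eta)$, and satisfies
\[
u(t,x)=\sum_{g\in G}Q(x-gy(t))+v(t,x),\qquad \|v[t]\|_\HH\le\eta,\qquad
\Big|\frac{y(t)}{R(t)}-\Gamma_\sigma(\theta(t))\Big|\le2\eta .
\]
Here $y(0)=R_0(1,1,0)$, $R(t)\ge R_0-1$, the function $\theta$ is continuous and increasing with $\theta(0)=0$, and
\[
R(t)\le\tfrac25\log t,\qquad \theta(t)\ge t^{3/5}\qquad\text{for large }t .
\]
The parameters $\xi$ so obtained form a compact subset of $\R^3$, and $\xi\mapsto\sigma$ is a well-defined continuous map of this set onto $\Sigma_N$.
\end{theorem}

All of these solutions lie on the threshold.

\begin{theorem}\label{thresh}
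There is $a_0>0$ such that, for $R_0$ sufficiently large, the following holds for every solution $u$ of Theorem~\ref{main}. The solution with data
\[
u[0]+\Big(a\sum_{g\in G}\rho(\cdot-gy(0)),\,0\Big)
\]
scatters to zero in forward time if $-a_0<a<0$, and blows up in finite forward time if $0<a<a_0$.
\end{theorem}

\begin{remark}
To our knowledge, these are the first finite energy solutions of a translation-invariant nonlinear dispersive equation on Euclidean space that realize symbolic dynamics for all positive times. The group of solitons has neither a limiting shape nor limiting directions. The data are explicit and exponentially decaying, so the motion is not steered by prepared incoming waves.
\end{remark}

\begin{remark}
We neither prove nor disprove the soliton resolution conjecture for \eqref{NLKG}. It predicts that $R(t)\to\infty$, through a loss of energy to radiation which is expected to be beyond all orders. We have no lower bound on this loss. The theorem shows that if the solitons do decouple, then they do so while performing an arbitrary prescribed choreography.
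\end{remark}

The proof has two stages. The first, in Sections~\ref{sec:mod} and~\ref{sec:decay}, shows that the centers obey Newton's law with a Yukawa attraction, up to errors which remain relatively small for all time. Let $h$ be the mechanical energy of the solitons. The equation for $v$ has a source of size $h$, which need not tend to zero. On the other hand $h$ may eventually become far smaller than the energy already radiated, so that energy estimates do not suffice.

We instead estimate $v$ pointwise. The basic tool is the combination of the explicit propagator with the energy flux through light cones, due to Morawetz and Strauss \cite{MS}. As in \cite{Tao,DM}, we treat the recent and the distant past separately. The flux bounds the influence of the past at lag $S$ by $S^{-1/2}$. This is not enough, because the radiation pressure is quadratic in $v$ and $S^{-1}$ is not integrable. The key point is Lemma~\ref{memory}, in which the finiteness of the energy improves this to $S^{-7/10}$ near the solitons.

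The second stage, in Sections~\ref{sec:ode} and~\ref{sec:proof}, concerns the centers. At large distances, an exponentially decaying attraction acts like a tether of length $\log(1/h)$ which can be attached or released. This leads to the curves $\Gamma_\sigma$. Symbolic dynamics for strong attractive forces is classical in the variational theory of the $N$-body problem \cite{Mo}, where the group $G$ has also been used \cite{FGN}. Our errors are not conservative, so we use a maximum principle instead. We combine it with a topological selection of the data, in the spirit of \cite{CMM,CM}. Theorem~\ref{thresh} is proved in Section~\ref{sec:thresh}.

\section{Modulation near four ground states}\label{sec:mod}

A constant $B\geq3$ will be fixed in Section~\ref{sec:ode}. Implicit constants may depend on $B$, but not on time, $\xi$ or $R_0$. The symbol $o(1)$ denotes a quantity which tends to zero as $R_0\to\infty$, uniformly in time and in $\xi$. We write $\|f\|_{H^s_\beta}=\|\ang x^\beta f\|_{H^s}$ and $L^2_\beta=H^0_\beta$.

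We use the following known facts.
\begin{itemize}
\item $|x|e^{|x|}Q$ has a positive limit at infinity, $Q'/Q\to-1$, and all derivatives of $Q$ and $\rho$ are $O(Q)$.
\item The kernel of $L_+$ is spanned by $\nabla Q$; see \cite{NSbook}.
\item $L_+$ has no eigenvalue in $(0,1]$ and no resonance at $1$. This \emph{gap property} was verified numerically in \cite{DS}. It was proved in \cite{CHS} for radial functions and in \cite{LY} in general.
\end{itemize}
Let $P_d$ be the orthogonal projection onto the span of $\rho$ and $\nabla Q$. Put $P_c=1-P_d$ and $K_+(t)=\sin(t\sqrt{L_+})/\sqrt{L_+}$. The weighted decay theorem of Komech and Kopylova \cite{KK} applies to potentials with $|V|+|\nabla V|\lesssim\ang x^{-3-}$ and no threshold eigenvalue or resonance. It gives
\begin{equation}\label{KK}
\|K_+(t)P_cf\|_{H^1_{-3}}\lesssim\ang t^{-3/2}\|f\|_{L^2_3}.
\end{equation}

Write $Q_y=Q(\cdot-y)$, $\rho_y=\rho(\cdot-y)$ and $U=\sum_{g\in G}Q_{gy}$. Let $\pi_i$ be the orthogonal projection onto $\be_i^\perp$ and let $r_i=r_i(y)=|\pi_iy|$, so that $y-g_iy=2\pi_iy$. Set
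\[
m=\|\partial_1Q\|_{L^2}^2,\qquad \II(d)=\int Q^3(x)Q(x-d\be_1)\,dx,\qquad P(y)=\frac1m\sum_{i=1}^3\II(2r_i).
\]
By dominated convergence, $\II(d)$ and $-\II'(d)$ are comparable to $e^{-d}/d$ for large $d$.

We now define the data. For $\xi\in\R^3$ let
\[
y_0=R_0(1,1,0),\qquad h_0=e^{-2R_0},\qquad \dot y_0=\sqrt{h_0+P(y_0)}\;\frac{(\xi_1,\xi_2,1)}{|(\xi_1,\xi_2,1)|}.
\]
Let $\Psi$ be the $G$-invariant linear combination of the functions $\rho_{gy_0}$ and $\partial_jQ_{gy_0}$ for which $\ang{\Psi,\rho_{y_0}}=1$ and $\ang{\Psi,\nabla Q_{y_0}}=0$. Its coefficients are bounded. We take
\begin{equation}\label{data}
u_\xi[0]=\Big(\sum_gQ_{gy_0},\ -\sum_g(g\dot y_0)\cdot\nabla Q_{gy_0}+\xi_3h_0^{19/20}\Psi\Big).
\end{equation}
The solution is $G$-invariant, and it is smooth as long as it is bounded in $\HH$.

As long as $v$ below is small and the $r_i$ are large, the implicit function theorem provides a unique smooth path $y(t)$, starting at $y_0$, such that
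\begin{equation}\label{decomp}
u=U+v,\qquad \ang{v,\nabla Q_y}=0 .
\end{equation}
Then $v(0)=0$, $\dot y(0)=\dot y_0$ and $v_t(0)=\xi_3h_0^{19/20}\Psi$. The remainder solves
\begin{equation}\label{veq}
(\Box+1)v=\NN:=Wv+F,\qquad W=3U^2+3Uv+v^2,\qquad F=U^3-\sum_gQ_{gy}^3-U_{tt}.
\end{equation}
Let $A=\ang{v,\nabla^2Q_y}$, a symmetric matrix, and let $\lambda=\ang{v,\rho_y}$. Define
\[
h=|\dot y|^2-P(y)-\frac4m\,\dot y\cdot A\dot y,\qquad R=\frac12\log\frac1h,\qquad \alpha=h^{-19/20}(\dot\lambda+k\lambda).
\]
Thus $h(0)=h_0$, $R(0)=R_0$ and $\alpha(0)=\xi_3$.

We say that $u$ is \emph{controlled} on $[0,t_1]$ if \eqref{decomp} holds there with $h>0$, and
\begin{equation}\label{H}
|y|\le2R,\qquad \min_ir_i\ge R-B,\qquad|\alpha|\le1,
\end{equation}
\begin{equation}\label{B}
\begin{gathered}
h\le2h_0,\qquad\|v\|_{L^\infty}\le h_0^{1/4},\qquad\|U^{1/4}v\|_{L^\infty}\le h^{9/10},\\
|\ang{v_t,\nabla^2Q_y}|+|\ang{v_t,\nabla\rho_y}|\le h^{2/3}.
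\end{gathered}
\end{equation}
These conditions hold at $t=0$ if $|\xi_3|\le1$. The first stage of the proof shows that control can only be lost through \eqref{H}.

\begin{prop}\label{pde}
Let $R_0$ be sufficiently large in terms of $B$. If $u$ is controlled on $[0,t_1]$, then all the inequalities in \eqref{B} are strict on $[0,t_1]$.
\end{prop}

For the rest of this section and in the next one, $u$ is controlled on $[0,t_1]$. We begin with the modulation equations.

\begin{lemma}\label{mod}
On $[0,t_1]$ we have
\begin{gather}
|\dot y|^2=(1+o(1))h,\qquad\ddot y=\tfrac12\nabla P(y)+O(h^{7/6}),\qquad|\dot h|\lesssim h^{23/10},\label{newton}\\
|F|\lesssim hU,\qquad\dot\alpha=k\alpha+o(1),\qquad|\lambda|\lesssim h^{19/20},\label{unstable}\\
E=4J(Q)+(2m+o(1))h_0,\qquad h+\tfrac1{8m}\|v[t]\|_\HH^2\le(1+o(1))h_0,\label{energy}\\
|\ang{v_t,\nabla^2Q_y}|+|\ang{v_t,\nabla\rho_y}|\lesssim h^{9/10}.\label{vt}
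\end{gather}
\end{lemma}

\begin{proof}
By \eqref{H} we have $P+|\nabla P|\lesssim h/R$. This gives the first claim in \eqref{newton}. Also $Q_{gy}Q_{g'y}\lesssim h$ for $g\neq g'$. Interpolating this with the integrability of powers of $U$, we see that the integral of one such product is $O(h^{9/10})$, and that the integral of two such products multiplied together is $O(h^{9/5})$. Moreover,
\begin{equation}\label{Wdiff}
|W-3Q_y^2|\,Q_y\lesssim hU+U|v|.
\end{equation}

Differentiating the orthogonality condition twice gives
\[
0=\ang{v_{tt},\nabla Q_y}-2\ang{v_t,\nabla^2Q_y}\dot y+O\big(h^{9/10}(|\ddot y|+h)\big).
\]
We insert $v_{tt}=(\Delta-1+W)v+F$ and estimate the resulting terms. By $L_+\nabla Q=0$ and \eqref{Wdiff},
\[
\ang{(\Delta-1+W)v,\nabla Q_y}=O(h^{9/5}).
\]
By the bounds on products,
\[
\Big\langle U^3-\sum_gQ_{gy}^3,\nabla Q_y\Big\rangle=\sum_i\ang{\nabla(Q_y^3),Q_{g_iy}}+O(h^{9/5})=-\frac m2\nabla P+O(h^{9/5}).
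\]
Since $\ang{\nabla^2Q,\nabla Q}=0$ by parity,
\[
-\ang{U_{tt},\nabla Q_y}=m\ddot y+O\big(h^{9/10}(|\ddot y|+h)\big).
\]
It follows that $|\ddot y|\lesssim h$ and
\[
m\ddot y=\frac m2\nabla P+2\ang{v_t,\nabla^2Q_y}\dot y+O(h^{9/5}).
\]
This gives the formula for $\ddot y$ and the bound on $F$. We have $\dot A=\ang{v_t,\nabla^2Q_y}+O(h^{7/5})$. The terms containing $\nabla P$ and $v_t$ therefore cancel in $\dot h$, leaving $O(|\dot y|h^{9/5})=O(h^{23/10})$.

Testing \eqref{veq} against $\rho_y$ in the same way, we find $\ddot\lambda=k^2\lambda+O(h)$. This gives the equation for $\alpha$. The quantity $\beta=h^{-19/20}(\dot\lambda-k\lambda)$ satisfies $\dot\beta=-k\beta+o(1)(1+|\beta|)$ and $|\beta(0)|\le1$. Hence $|\beta|\le1$, and \eqref{unstable} follows.

Next we expand the energy. We have
\[
\tfrac12\|U_t\|_{L^2}^2=2m|\dot y|^2+O(h^{9/5}),\qquad J(U)=4J(Q)-2mP+O(h^{9/5}).
\]
Also $\ang{U_t,v_t}=-4\dot y\cdot A\dot y$ by \eqref{decomp}, and $J'(U)=O(hU)$. The terms $\int U^2v^2$ and $\int Uv^3$ are $O(h^{9/5})$. Therefore
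\[
E=4J(Q)+2mh+O(h^{9/5})+\tfrac12\|v[t]\|_\HH^2-\tfrac14\|v\|_{L^4}^4 .
\]
Since $\|v\|_{L^\infty}\le1$, comparing the times $0$ and $t$ yields \eqref{energy}.

Finally, fix $t$. Let $\varphi$ be a component of $\nabla^2Q_{y(t)}$ or $\nabla\rho_{y(t)}$, and put $f(s)=\ang{v(s),\varphi}$. By \eqref{veq}, $|f|+|f''|\lesssim h(t)^{9/10}$ on $[t-1,t]\cap[0,t]$. Also $|f'(0)|\lesssim h_0^{19/20}$, which we use if $t<1$. Hence $|f'(t)|\lesssim h(t)^{9/10}$, which is \eqref{vt}.
\end{proof}

\section{Pointwise decay of the remainder}\label{sec:decay}

It remains to improve the two pointwise bounds in \eqref{B}. The free propagator $K(t)=\sin(t\sqrt{1-\Delta})/\sqrt{1-\Delta}$ has the kernel
\[
K(t,z)=\frac{\delta(t-|z|)}{4\pi t}-\frac{J_1(\sqrt{t^2-|z|^2})}{4\pi\sqrt{t^2-|z|^2}}\,\mathbf 1_{|z|<t},
\]
where $J_1$ is the Bessel function. It is dominated by
\[
\KK(t,z)=t^{-1}\delta(t-|z|)+(1+t^2-|z|^2)^{-3/4}\mathbf 1_{|z|<t}.
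\]
For an interval $I\subset[0,t]$ we write
\[
\KK_If(t,x)=\int_I\int\KK(t-s,x-z)f(s,z)\,dz\,ds .
\]
Set $\WW=U^{1/2}+v^2$. Then $|W|\lesssim\WW\lesssim1$, and $\|\WW(s)\|_{L^1}\lesssim1$ by \eqref{energy}.

\begin{lemma}\label{block}
Let $t\le t_1$ and $\tau,S\ge1$. If $I\subset[0,t-\tau]$ has length at most $S$, then
\[
\KK_I\WW(t,x)\lesssim\tau^{-3/4}S^{1/4}.
\]
\end{lemma}

\begin{proof}
We first claim that, for all $t\le t_1$ and all $x$,
\begin{equation}\label{flux}
\int_{|z-x|<t}\WW(t-|z-x|,z)\,dz\lesssim1 .
\end{equation}
Since $|\dot y|\le\frac12$, the maps $z\mapsto z-gy(t-|z-x|)$ are uniformly bi-Lipschitz. This bounds the contribution of $U^{1/2}$. By the energy identity on the backward cone, the integral of
\[
\frac12\Big|\nabla u-\frac{z-x}{|z-x|}u_t\Big|^2+\frac12u^2-\frac14u^4
\]
over the mantle equals the energy in the base, which is $O(1)$. As $\|v\|_{L^\infty}$ is small, $\frac12u^2-\frac14u^4\ge\frac18v^2-CU^{1/2}$. This proves \eqref{flux}.

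By \eqref{flux}, the singular part of $\KK$ contributes $O(\tau^{-1})$. The regular part is at most $(\tau d)^{-3/4}$, where $d=t-s-|x-z|$. For $d\le S$ we apply \eqref{flux} to the cones with vertices $(t-d,x)$. For $d>S$ we use the $L^1$ bound at each time in $I$. The total is at most a constant times
\[
\int_0^S(\tau d)^{-3/4}\,\mathrm dd+S(\tau S)^{-3/4}\lesssim\tau^{-3/4}S^{1/4}.\qedhere
\]
\end{proof}

In particular, the lags $t-s\in[\tau,2\tau]$ contribute $O(\tau^{-1/2})$. The lags in $[0,1]$ contribute $O(1)$.

Fix $t_0\in[0,t_1]$ and put $S(t)=1+t-t_0$. Let $w>0$ be a continuous weight on $[t_0,t_1]\times\R^3$ which is radial in $x$. We call $w$ \emph{tempered} if, for all $t_0\le s\le t\le t_1$ and $0\le\tau\le t-t_0$,
\begin{equation}\label{temp}
w(s,z)\lesssim\ang{x-z}\frac{S(t)}{S(s)}\,w(t,x),\qquad \KK_{[t_0,t-\tau]}(\WW w)(t,x)\lesssim\ang\tau^{-1/20}w(t,x).
\end{equation}
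We shall only use positive linear combinations of the three weights
\[
1,\qquad\ang x^{-2/5},\qquad w_2(t,x)=\min\big\{S(t)^{-1/2},\,S(t)^{-7/10}\ang x^{2/5}\big\}.
\]
These are tempered, with uniform constants. The first condition in \eqref{temp} is clear. For the first two weights, the lags of size $2^j$ contribute $2^{-j/2}2^{2j/5}w(t,x)$, which gives the second condition. The same bound holds for $w_2$ at the times $s$ with $S(s)\ge S(t)/2$. For the earlier times, split into blocks where $S(s)\sim2^j$. By Lemma~\ref{block} they contribute
\[
\sum_{j\ge0}S(t)^{-3/4}2^{j/4}2^{-j/2}\lesssim S(t)^{-3/4}\le S(t)^{-1/20}w_2(t,x).
\]

The next lemma says that $v$ inherits any tempered bound obeyed by its free evolution.

\begin{lemma}\label{weighted}
Let $w$ be tempered, and let $v_L$ be the free wave with $v_L[t_0]=v[t_0]$. Suppose that $|v_L|\le w$ and $h(t)^{19/20}\le w(t,y(t))$ on $[t_0,t_1]$. If $R_0$ is large, then $|v|\lesssim w$ on $[t_0,t_1]\times\R^3$.
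\end{lemma}

\begin{proof}
Put $w_*(t)=w(t,y(t))$. By \eqref{unstable} and \eqref{temp}, $|F|\lesssim w_*U\lesssim U^{1/2}w$. For any $L$, Duhamel's formula and Gronwall's inequality on backward cones give $|v|\le C_Lw$ for $t\le t_0+2L$. In particular $X:=\sup|v|/w$ is finite, and
\[
|\NN|\lesssim(1+X)\WW w .
\]

\emph{Step 1: the linearized flow on a window.} We claim that for fixed $L\ge1$ and every $t$ there is a $G$-invariant splitting $v(t)=v^o(t)+v^n(t)$ such that
\begin{equation}\label{split}
\begin{gathered}
|v^o(t)|\le Yw(t,\cdot),\qquad\|v^n(t,\cdot+y(t))\|_{H^1_{-3}}\le Yw_*(t),\\
Y=\big(CL^{-1/20}+o(1)\big)X+C_L ,
\end{gathered}
\end{equation}
with $C$ independent of $L$. For $t\le t_0+2L$ we take $v^n=0$.

Otherwise let $t'=t-L$, let $v^o$ be the free wave with data $v[t']$, and let $v^n=v-v^o$. For $s\in[t',t]$,
\[
v^o(s)=v_L(s)+\int_{t_0}^{t'}K(s-s')\NN(s')\,ds' .
\]
By \eqref{temp},
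\begin{equation}\label{old}
|v^o(s,z)|\lesssim\big(1+X\ang{s-t'}^{-1/20}\big)w(s,z).
\end{equation}
At $s=t$ this is the first bound in \eqref{split}.

Now move the origin to $y(t)$. Then $w(s,z)\lesssim\ang zw_*(t)$ on the window, and
\[
(\partial_s^2+L_+)v^n=3Q^2v^o+\mathcal E,\qquad\mathcal E=(W-3Q^2)v+F,\qquad v^n[t']=0 .
\]
On the window, $W-3Q^2$ is bounded and tends to zero locally uniformly as $R_0\to\infty$. Indeed, $\dot y$ and $v$ are small and the other three solitons are far away. Since $\ang z^{-2}\in L^2$, we get
\[
\|\mathcal E(s)\|_{L^2_{-3}}\le(C+o(1)X)\,w_*(t).
\]
By the weighted energy inequality, $K_+(\tau)P_c$ maps $L^2_{-3}$ to $H^1_{-3}$ with norm at most $C_L$ for $0\le\tau\le L$. We use this for $\mathcal E$, and \eqref{KK} and \eqref{old} for $Q^2v^o$. This gives
\[
\frac{\|P_cv^n(t)\|_{H^1_{-3}}}{w_*(t)}\lesssim\int_{t'}^t\ang{t-s}^{-3/2}\big(1+X\ang{s-t'}^{-1/20}\big)\,ds+C_L(1+o(1)X),
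\]
and the integral is $O(1+XL^{-1/20})$.

For the discrete part, $P_dv^n(t)=\lambda(t)\rho-P_dv^o(t)$ by \eqref{decomp}. This is $O\big((1+XL^{-1/20})w_*(t)\big)$ by \eqref{unstable} and \eqref{old}. The claim follows.

\emph{Step 2: recovering the pointwise bound.} Fix $\tau\ge1$ and apply Duhamel's formula at $(t,x)$. By \eqref{temp}, the lags larger than $\tau$ contribute at most $C(1+X)\tau^{-1/20}w(t,x)$.

For the remaining lags we use
\[
|\NN|\lesssim U|v^o|+U|v^n|+|v|^3+|F|.
\]
The terms other than $U|v^n|$ are $O\big((1+Y+o(1)X)w\big)$. For $0<d\le\tau$, the trace inequality gives
\[
\int\KK(d,x-z)|f(z)|\,dz\le C_\tau\|f\|_{H^1(|z-x|<\tau)}.
\]
Moreover, by \eqref{split}, \eqref{temp} and $G$-invariance,
\[
\|Q_{gy(s)}v^n(s)\|_{H^1(|z-x|<\tau)}\le C_\tau\ang{x-gy(s)}^{-1}Yw_*(s)\le C_\tau Yw(t,x).
\]
Altogether,
\[
X\le C+C\tau^{-1/20}X+C_\tau(1+Y+o(1)X).
\]
We choose $\tau$ large, then $L$ large, and then $R_0$ large. All the terms containing $X$ are then absorbed on the left.
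\end{proof}

We first apply the lemma with $t_0=0$. Let $v_0(t)=K(t)v_t(0)$. The decay of free waves with Schwartz data \cite[Section~7.2]{Ho} gives
\begin{equation}\label{v0}
|v_0(t,x)|\lesssim h_0^{19/20}\sum_g\ang{t+|x-gy_0|}^{-3/2}.
\end{equation}
Since $|y|\le\log(1/h)$ and $h\le2h_0$, the weight $w=h_0^{1/2}\ang x^{-2/5}$ satisfies the hypotheses. Therefore
\begin{equation}\label{spatial}
|v|\lesssim h_0^{1/2}\ang x^{-2/5},\qquad|\NN|\lesssim\WW\ang x^{-2/5}\qquad\text{on }[0,t_1]\times\R^3 .
\end{equation}

We can now prove that the radiation forgets its past. The bound does not depend on how long that past is.

\begin{lemma}\label{memory}
For every $t_0\in[0,t_1]$, the free wave $v_L$ with $v_L[t_0]=v[t_0]$ satisfies $|v_L|\lesssim w_2$ on $[t_0,t_1]\times\R^3$.
\end{lemma}

\begin{proof}
Write $S=S(t)$. We have
\[
v_L(t)=v_0(t)+\int_0^{t_0}K(t-s)\NN(s)\,ds,
\]
and $|v_0(t)|\lesssim S^{-3/2}$ by \eqref{v0}. All lags in the integral are at least $S-1$. Summing Lemma~\ref{block} over dyadic blocks, we get $|v_L|\lesssim S^{-1/2}$. It remains to prove that $|v_L(t,x)|\lesssim S^{-7/10}$ when $S$ is large and $|x|\le S^{1/2}$.

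Choose $\varphi\in C_c^\infty(|x|<1)$ with integral one and with vanishing moments of orders $1,\dots,5$. Put $\varphi_\varrho=\varrho^{-3}\varphi(\cdot/\varrho)$ with $\varrho=S^{7/15}$. By \eqref{energy},
\[
|\varphi_\varrho*v_L(t)|\lesssim\varrho^{-3/2}\|v[t_0]\|_\HH\lesssim S^{-7/10}.
\]

To estimate $v_L-\varphi_\varrho*v_L$ at $x$, consider the lags in a dyadic block $[\tau,2\tau]$ with $\tau\ge S-1$. By \eqref{spatial} and Lemma~\ref{block}, the part of $\NN$ in $|z|>\tau^{1/2}$ contributes $O(\tau^{-1/5}\tau^{-1/2})$ at every point.

For the part in $|z|\le\tau^{1/2}$, the kernel is only evaluated at points of size $O(\tau^{1/2})$. There $K(d,z)=f(d^2-|z|^2)$, where $|f^{(j)}(\mu)|\lesssim\mu^{-3/4-j/2}$ for $\mu\geq1$. Hence $|\nabla_z^6K|\lesssim\tau^{-9/2}$ in that region. By Taylor's formula and $\|\NN(s)\|_{L^1}\lesssim1$, this part contributes $O(\varrho^6\tau^{-7/2})$ to $v_L-\varphi_\varrho*v_L$.

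Summing over the blocks gives $S^{-7/10}+S^{14/5-7/2}=2S^{-7/10}$, up to a constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pde}]
The first, second and fourth inequalities in \eqref{B} are strict by \eqref{energy}, \eqref{spatial} and \eqref{vt}.

For the third, fix $t\le t_1$. By \eqref{newton}, $h^{-13/10}$ has bounded derivative. So there is a constant $c>0$ such that, with
\[
T=c\,h(t)^{-13/10},\qquad t_0=\max\{0,t-T\},
\]
the function $h$ is comparable to $h(t)$ on $[t_0,t]$. We apply Lemma~\ref{weighted} on this interval.

If $t_0=0$, then \eqref{v0} allows the constant weight $w=Ch(t)^{19/20}$. If $t_0>0$, then Lemma~\ref{memory} allows $w=C(h(t)^{19/20}+w_2)$, and $S(t)^{-7/10}\lesssim h(t)^{91/100}$. In both cases
\[
|v(t,x)|\lesssim h(t)^{91/100}\ang x^{2/5}.
\]
As $|y|\le2R$, we obtain $\|U^{1/4}v(t)\|_{L^\infty}\lesssim h^{91/100}R=o(1)\,h^{9/10}$.
\end{proof}

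\section{The motion of the centers}\label{sec:ode}

Fix $\sigma\in\Sigma_N$, and let $0<\eta\le1/10$; we are free to decrease $\eta$. We use the frame \eqref{frame} to define $\theta(t)$, $b_j$, $p_j$ and $V$ by
\begin{equation}\label{coord}
y=\sum_{j=1}^2R(1+b_j)\,\bn_j(\theta),\qquad\dot y=V\bd,\qquad\bd=\bt(\theta)+\sum_{j=1}^2p_j\bn_j(\theta).
\end{equation}
Initially $\theta=0$, $b=0$ and $p=(\xi_1,\xi_2)$. We call $u$ \emph{admissible} on $[0,t_1]$ if it is controlled there, and \eqref{coord} holds with continuous $\theta$, with $V>0$, and with
\[
|b_j|\le\eta,\qquad|p_j|\le\eta .
\]
Then $|y|<2R$ holds automatically.

Put $c=(c_1,c_2)$ and $\ell=R(1+c\cdot b)$. Differentiating \eqref{coord} gives $\dot\theta=V/\ell>0$. We may therefore use $\theta$ as the independent variable, and we denote $d/d\theta$ by a prime. We have $y'=\ell\bd$ and
\[
\bd'=(c\cdot p)\bt+\sum_j(p_j'-c_j)\bn_j .
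\]
The vector $\bn_j-p_j\bt$ is orthogonal to $\bd$. Taking the scalar product of $\ddot y$ with it, we find
\[
p_j'=c_j+(c\cdot p)p_j+\frac\ell{V^2}\,\ddot y\cdot(\bn_j-p_j\bt).
\]
Since $V^2$ is comparable to $h=e^{-2R}$ and $R/2\le r_i\le2R$, we can write
\[
\frac12\nabla P=-\frac{V^2}{R^2}\sum_{i=1}^3\nu_i\,e^{2(R-r_i)}\pi_iy,\qquad C_1^{-1}\le\nu_i\le C_1 .
\]
For large $R_0$, the constant $C_1$ is independent of $B$ and $\eta$.

By Lemma~\ref{mod}, an admissible solution therefore gives a solution of
\begin{equation}\label{sys}
\begin{aligned}
b_j'&=(1+c\cdot\bar b)\,p_j-(1+\bar b_j)R'/R,&\qquad R'&=\chi(R)f_3,\\
p_j'&=c_j+(c\cdot\bar p)\,\bar p_j-D_j+f_j,&\alpha'&=\kappa(\alpha+f_4).
\end{aligned}
\end{equation}
Here a bar denotes truncation of each component to $[-\eta,\eta]$. The function $\chi:\R\to[0,1]$ is Lipschitz, equals $1$ on $[R_0-1,\infty)$, and vanishes on $(-\infty,R_0-2]$. Further,
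\[
D_j=\frac{1+c\cdot\bar b}R\sum_{i=1}^3\Lambda_i\,\pi_i\bar y\cdot(\bn_j-\bar p_j\bt),\qquad\Lambda_i=\nu_i\,e^{2\min\{R-r_i(\bar y),\,B\}},
\]
where $\bar y=\sum_j\bar a_j\bn_j$ and $\bar a_j=R(1+\bar b_j)$. The coefficients $\nu_i$, $f_j$ and $\kappa=k/\dot\theta$ are functions of $\theta$, continuous on each $I_n$, and
\begin{equation}\label{coef}
C_1^{-1}\le\nu_i\le C_1,\quad|f_1|,|f_2|\le R_0^{-1},\quad|f_3|\le1,\quad|f_4|\le\tfrac12,\quad\kappa\ge0 .
\end{equation}
The truncations have no effect on admissible solutions. Their purpose is to make \eqref{sys} solvable for all $\theta$ and all initial values. In the rest of this section, the coefficients are arbitrary functions of this kind subject to \eqref{coef}.

We now fix $B\ge3$ with $e^{2B-2}\ge100C_1$. Then we take $\eta$ so small that $32C_1\sqrt\eta\,e^{2B}\le1$.

\begin{lemma}\label{apriori}
Let $R_0$ be sufficiently large in terms of $N$ and $\eta$, and let $\Theta=n\pi/2$ with $n\ge1$. Every solution of \eqref{sys} on $[0,\Theta]$ with
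\[
R(0)=R_0,\qquad b(0)=b(\Theta)=0,\qquad\alpha(\Theta)=0
\]
satisfies $|b_j|<\eta$, $|p_j|<\eta$, $r_i>R-B$ and $|\alpha|\le\frac12$ on $[0,\Theta]$.
\end{lemma}

\begin{proof}
The bound on $\alpha$ follows by integrating its equation backward from $\Theta$. Note that $R\ge R_0-2$ and $|R'|\le1$.

\emph{Step 1: the structure of the force.} On a given interval $I_n$, let $j$ be the index with $c_j=1$, and let $j'$ be the other one. Then $\bn_{j'}=\pm\be_{i_0}$ for some $i_0$, and
\[
\pi_{i_0}\bar y=\bar a_j\bn_j,\qquad\pi_i\bar y=\bar a_{j'}\bn_{j'}+\zeta_i\quad(i\ne i_0),\qquad\zeta_i=\bar a_j\pi_i\bn_j\perp\bn_{j'} .
\]
We say that the axis $i_0$ \emph{belongs} to $j$, and that the other two axes belong to $j'$. All the products $\pi_i\bar y\cdot\bn_l$ are nonnegative. If $i$ belongs to $l$, then $r_i\ge\bar a_l=\pi_i\bar y\cdot\bn_l$, with equality when $c_l=1$.

The axis $i_0$ does not contribute to $D_{j'}$. An axis $i\ne i_0$ contributes at most $2\Lambda_i|\zeta_i|/R$ to $D_j$ in absolute value. If $|\zeta_i|\le2\sqrt\eta R$, this is at most $4C_1\sqrt\eta\,e^{2B}\le\frac18$. Otherwise $r_i\ge(1+\eta)R$, and it is $o(1)$. Let $\Lambda^{(l)}$ be the sum of the $\Lambda_i$ over the axes which belong to $l$. We conclude that
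\begin{equation}\label{D}
\tfrac12\Lambda^{(l)}-\tfrac14c_l\le D_l\le2\Lambda^{(l)}+\tfrac14c_l,\qquad l=1,2 .
\end{equation}

\emph{Step 2: the positions.} Fix $\delta\in(0,\eta)$. We claim that $|b_j|\le\delta$ if $R_0$ is large.

Suppose that $M=\max b_j>\delta$, and let $\theta_0\in(0,\Theta)$ be a maximum point. The left derivative of $b_j$ at $\theta_0$ is nonnegative, so $p_j(\theta_0)\ge-o(1)$. As long as $b_j\ge\delta/2$, we have $\Lambda^{(j)}\le2C_1e^{-\delta R}=o(1)$. Then \eqref{D} gives
\[
p_j'\ge\tfrac12\ \text{ where }c_j=1,\qquad p_j'\ge-|p_j|-o(1)\ \text{ where }c_j=0 .
\]
Let $\theta_1$ be the right endpoint of the first interval $I_l\subset[\theta_0,\infty)$ on which $c_j=1$. Since $\sigma\in\Sigma_N$, we have $\theta_1-\theta_0\le(N+2)\pi/2$. By Gronwall's inequality, $p_j\ge-o(1)$ and $b_j\ge M-o(1)$ on $[\theta_0,\min\{\theta_1,\Theta\}]$.

If $\Theta\le\theta_1$, this contradicts $b_j(\Theta)=0$. Otherwise we integrate $p_j'\ge\frac12$ twice over $I_l$, and find $b_j(\theta_1)\ge M+\frac14$. This is again a contradiction.

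Next suppose that $\min b_j<-\delta$. As long as $b_j\le-\delta/2$, we have $\Lambda^{(j)}\ge e^{2B}/C_1\ge100$ where $c_j=1$. Hence \eqref{D} gives
\[
p_j'\le-\tfrac12\ \text{ where }c_j=1,\qquad p_j'\le|p_j|+o(1)\ \text{ where }c_j=0 .
\]
The previous argument now applies to $-b_j$ and $-p_j$. This proves the claim.

\emph{Step 3: the slopes.} We have $|p_j'|\le C(B)$. If $|p_j|\ge\eta$ at some point, then $|p_j|\ge\eta/2$ on an adjacent interval of length $\eta/(2C(B))$. On that interval $b_j$ changes by at least $c(B)\eta^2$. This contradicts Step 2 if $\delta$ is small. Thus $\bar b=b$ and $\bar p=p$, and $y:=\bar y$ satisfies
\[
y'=\ell\bd,\qquad\bd'=(c\cdot p)\bd+\sum_j(f_j-D_j)\bn_j .
\]

\emph{Step 4: the distances.} These identities and Step 1 give $(r_i^2)'=2\ell\,\pi_iy\cdot\bd$ and
\[
(\pi_iy\cdot\bd)'=\ell|\pi_i\bd|^2+(c\cdot p)\,\pi_iy\cdot\bd+\sum_j(f_j-D_j)\,\pi_iy\cdot\bn_j\le R\big(10-\tfrac14\Lambda_i\big).
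\]
Suppose that $r_i\le R-B$ at $\theta_0$. Move away from $\theta_0$ by at most one unit, forward if $\pi_iy\cdot\bd\le0$ at $\theta_0$ and backward otherwise. As long as $r_i\le r_i(\theta_0)$, we have $R-r_i\ge B-1$. Hence $\Lambda_i\ge100$ and $(\pi_iy\cdot\bd)'\le-R$. So $r_i$ keeps decreasing as we move.

We cannot reach $0$ or $\Theta$ in this way, because $r_i\ge R$ there. After one unit, $r_i^2$ has therefore dropped by at least $R^2/3$. This contradicts $r_i\ge(1-\eta)R$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Fix $\sigma\in\Sigma_N$ and $\Theta=n\pi/2$. Let $\mathcal Z$ be the set of pairs $(\xi,\vartheta)\in\R^3\times[0,\Theta]$ such that $u_\xi$ is admissible until $\theta$ reaches $\vartheta$. It contains $(\xi,0)$ whenever $|\xi_1|,|\xi_2|\le\eta$ and $|\xi_3|\le1$.

On $\mathcal Z$ we have $R\le R_0+\Theta$, so the corresponding times are bounded. The solutions are bounded in $\HH$ by \eqref{energy}, and admissibility is expressed by closed conditions. By continuous dependence on the data in $H^3\times H^2$, the set $\mathcal Z$ is compact. For the same reason, the coefficients $\nu_i$, $f_j$, $\kappa$ are continuous functions of $(\xi,\theta)$ on each set $\mathcal Z\cap(\R^3\times I_l)$. By Tietze's theorem we extend them continuously to $\R^3\times I_l$, preserving the bounds \eqref{coef}.

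For every $\xi\in\R^3$, we solve \eqref{sys} on $[0,\Theta]$ with these coefficients and with the initial values
\[
b=0,\qquad p=(\xi_1,\xi_2),\qquad R=R_0,\qquad\alpha=\xi_3 .
\]
The solution exists, is unique, and depends continuously on $\xi$.

Since $|p_j'|\le C(B)$, there is $M=M(\Theta)$ such that $\pm b_j(\Theta)>0$ whenever $\xi_j=\pm M$, for $j=1,2$. Also $\pm\alpha(\Theta)\ge1$ whenever $\xi_3=\pm1$. By the Poincar\'e--Miranda theorem there is $\xi\in[-M,M]^2\times[-1,1]$ with
\[
b(\Theta)=0,\qquad\alpha(\Theta)=0 .
\]
Lemma~\ref{apriori} applies to this solution of \eqref{sys}. In particular $(\xi,0)\in\mathcal Z$.

Let $\vartheta$ be maximal with $(\xi,\vartheta)\in\mathcal Z$. On $[0,\vartheta]$, the parameters of $u_\xi$ solve the same initial value problem, so they coincide with the solution just found. By Lemma~\ref{apriori} and Proposition~\ref{pde}, all the inequalities defining admissibility are then strict at $\vartheta$. They persist for a further short time, so $\vartheta=\Theta$.

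We have shown that the compact set
\[
\mathcal C_{\sigma,n}=\{\xi:\ u_\xi\text{ is admissible until }\theta=n\pi/2\}
\]
is nonempty. These sets decrease with $n$, so they have a common point $\xi$. As $0<\dot\theta\le1$, the solution $u_\xi$ is admissible on $[0,\infty)$. The bounds on $E$, $v$ and $y$, and the lower bound on $R$, follow from \eqref{energy} and \eqref{coord}.

By \eqref{newton}, $h(t)^{-13/10}\le h_0^{-13/10}+Ct$. Thus for large $t$,
\[
R(t)\le\tfrac5{13}\log t+C,\qquad\dot\theta\gtrsim e^{-R}/R\gtrsim t^{-5/13}/\log t .
\]
This gives the remaining bounds on $R$ and $\theta$.

Finally, $\mathcal C_{\sigma,n}$ depends only on the word $\sigma_0\dots\sigma_{n-1}$. Different words give disjoint sets. Indeed, the path $y$ is determined by $u_\xi$. After $\theta=l\pi/2$, the next coordinate of $y$ to vanish is the one in the direction $\bn_{\sigma_l}(l\pi/2)$, and this determines $\sigma_l$ inductively. Hence $\bigcap_n\bigcup_\sigma\mathcal C_{\sigma,n}$ is compact, and the map $\xi\mapsto\sigma$ is well defined and continuous on it. We have just seen that it is onto. \qed

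\section{The threshold property}\label{sec:thresh}

We first recall a classical blow-up criterion; compare \cite{PS,Ca}.

\begin{lemma}\label{blow}
A solution of \eqref{NLKG} with $E>0$ blows up in finite forward time if and only if $\ang{u,u_t}>2E$ at some time.
\end{lemma}

\begin{proof}
Let $\mathcal M=\|u\|_{L^2}^2$. Then
\[
\mathcal M''=6\|u_t\|_{L^2}^2+2\|u\|_{H^1}^2-8E\ge3|\mathcal M'|-8E .
\]
Suppose that $\mathcal M'>4E$ at some time and that $u$ is global. Then $\mathcal M'$ increases from that time on, and $\mathcal M\to\infty$. So eventually $\mathcal M\mathcal M''\ge\frac32(\mathcal M')^2$. The positive function $\mathcal M^{-1/2}$ is then concave and strictly decreasing on a half-line, which is impossible.

Conversely, suppose that $u$ blows up at $t_*$. The inequality $\frac d{dt}\|u[t]\|_\HH\lesssim\|u[t]\|_\HH^3$ gives $\|u[t]\|_\HH^2\gtrsim(t_*-t)^{-1}$. Hence $\mathcal M'\to\infty$ as $t\to t_*$.
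\end{proof}

\begin{proof}[Proof of Theorem~\ref{thresh}]
\emph{Step 1: ejection.} Let $\tilde u$ be the perturbed solution and let $z=\tilde u-u$. Define
\begin{gather*}
\mu_\pm=\ang{z_t\pm kz,\rho_y},\qquad\zeta=\ang{z,\nabla Q_y},\qquad\zeta_1=\ang{z_t,\nabla Q_y},\\
H=\|z_t\|_{L^2}^2+\ang{(-\Delta+1-3U^2)z,z}.
\end{gather*}
While $\|z[t]\|_\HH\le1$, put $\epsilon=o(1)+C\|z[t]\|_\HH$. Then $\|(\Box+1-3U^2)z\|_{L^2}\le\epsilon\|z\|_{H^1}$. Since $\dot y=o(1)$, it follows that
\begin{equation}\label{cone}
|\dot\mu_\pm\mp k\mu_\pm|+|\dot\zeta-\zeta_1|+|\dot\zeta_1|\le\epsilon\|z[t]\|_\HH,\qquad|\dot H|\le\epsilon\|z[t]\|_\HH^2 .
\end{equation}
The quadratic form of $L_+$ is coercive on the orthogonal complement of $\rho$ and $\nabla Q$. Localizing around the four centers and using $G$-invariance, we get
\begin{equation}\label{coer}
\|z[t]\|_\HH^2\lesssim|H|+\mu_+^2+\mu_-^2+|\zeta|^2 .
\end{equation}
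Initially, $\mu_+=(k+o(1))a$ and $\|z[0]\|_\HH\lesssim|a|$.

Make the bootstrap assumption $\|z[t]\|_\HH\le M|\mu_+|$. As long as $\epsilon M^2$ is small, \eqref{cone} gives $k/2\le\dot\mu_+/\mu_+\le2k$. Integrating the other inequalities in \eqref{cone}, we find
\[
|\mu_-|+|\zeta_1|+|\zeta|+|H|^{1/2}\le C|\mu_+|,
\]
with $C$ independent of $M$. By \eqref{coer}, this closes the bootstrap for a fixed large $M$. So for a fixed small $\delta>0$, large $R_0$ and small $a\ne0$, there is a time $t_*\gtrsim\log(\delta/|a|)$ such that
\begin{equation}\label{exit}
\mu_+(t_*)=\delta\operatorname{sign}a,\qquad\|z[t_*+s]\|_\HH\le M\delta e^{ks/2}\quad\text{for }-t_*\le s\le0 .
\end{equation}

\emph{Step 2: the profile.} Suppose that the theorem is false. Then there is a sequence of counterexamples $\tilde u_n$, with $R_0\to\infty$ and with $a_n\to0$ of a fixed sign. Let $t_n\to\infty$ be the times in \eqref{exit}, and let $y_n$ be the value of $y$ at $t_n$.

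Along a subsequence, $\tilde u_n(t_n+s,\cdot+y_n)$ converges weakly in $\HH$, for each $s\le0$, to a solution $\phi$ of \eqref{NLKG}. It satisfies
\[
\|\phi[s]-(Q,0)\|_\HH\le M\delta e^{ks/2},\qquad\ang{\phi_s(0)+k(\phi(0)-Q),\rho}=\delta\operatorname{sign}a_n .
\]
For small $\delta$, these conditions determine $\phi$. This is the usual contraction argument for the unstable manifold: one integrates the unstable component from $s=0$, and the other components, whose linear evolution grows at most linearly, from $s=-\infty$. By uniqueness, $\phi$ is radial. Its energy is $J(Q)$, and $2k\ang{\phi(0)-Q,\rho}=\delta\operatorname{sign}a_n+O(\delta^2)$.

By \cite[Theorem~1.2]{NS1}, a radial solution of energy $J(Q)$ which leaves $Q$ in this way scatters to zero if $\ang{\phi(0)-Q,\rho}<0$, and blows up if $\ang{\phi(0)-Q,\rho}>0$. So $\phi$ scatters if $a_n<0$ and blows up if $a_n>0$.

\emph{Step 3: superposition.} Let
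\[
\Phi_n(s)=\sum_g\phi(s,\cdot-gy_n),\qquad\omega_n(s)=\tilde u_n(t_n+s)-\Phi_n(s).
\]
Fix $S>0$. On $[-S,0]$ we have $\|\omega_n[s]\|_\HH\lesssim\delta e^{ks/2}+o(1)$, and $\omega_n(s,\cdot+gy_n)\rightharpoonup0$ for each $g$. Moreover,
\[
(\Box+1)\omega_n=\omega_n^3+3\Phi_n\omega_n^2+3\Phi_n^2\omega_n+\Big(\Phi_n^3-\sum_g\phi(s,\cdot-gy_n)^3\Big).
\]
The last three terms tend to zero in $L^1([-S,0];L^2)$. This follows from Rellich's theorem, the separation of the centers, and dominated convergence. Gronwall's inequality gives
\[
\limsup_n\|\omega_n[0]\|_\HH\lesssim e^{-kS/2}.
\]
As $S$ is arbitrary, $\omega_n[0]\to0$ in $\HH$.

Let $I=[0,s_1)$ be any interval with $\phi\in L^3(I;L^6)$. Then $\Phi_n$ is bounded in $L^3(I;L^6)$, and it solves \eqref{NLKG} up to an error which tends to zero in $L^1(I;L^2)$. By the perturbation lemma \cite[Lemma~2.19]{NSbook}, for large $n$ the solution $\tilde u_n(t_n+\cdot)$ exists on $I$, and $\omega_n\to0$ in $L^3(I;L^6)$ and uniformly in $\HH$.

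If $a_n<0$ we take $s_1=\infty$, and conclude that $\tilde u_n$ scatters. If $a_n>0$, Lemma~\ref{blow} provides a time $s$ at which $\ang{\phi,\phi_s}>2J(Q)$. At the time $t_n+s$ we then have $\ang{\tilde u_n,\partial_t\tilde u_n}\to4\ang{\phi,\phi_s}>8J(Q)$, while the energy of $\tilde u_n$ tends to $4J(Q)$. By Lemma~\ref{blow}, $\tilde u_n$ blows up for large $n$. Both conclusions contradict the choice of the sequence.
\end{proof}

\end{document}
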